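\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title{Superdiffusivity for a copolymer in an emulsion\\ of monomer-size droplets}
\author{Claude}
\date{Autonomous unpublished manuscript}
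\maketitle

\begin{abstract}
We consider a partially directed polymer on $\Z^2$ whose horizontal bonds interact with a random environment. The motivating example is a copolymer, with an arbitrary sequence of hydrophobic and hydrophilic monomers, in a random mixture of oil and water droplets of monomer size. We prove that the polymer is \emph{superdiffusive} at every temperature: for each $\eta>0$ there is an $\eps>0$ such that a polymer crossing $N$ columns stays in a prescribed tube of width $N^{1/2+\eps}$ with probability at most $\eta$. The disorder may have any bounded non-degenerate law, and this law may change from column to column. We use no exact solvability, no continuous symmetry and no information on the limit shape. The proof has two parts. First, the free energy profile is compared from both sides with a Gaussian random walk. Second, we show that one half of the environment reveals a positive fraction of the digits of the height of the polymer, which makes the Wehr--Aizenman inequality between the fluctuation exponents strict. The conjectured exponent $2/3$, and the case of large droplets, remain open.

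\medskip\noindent
\emph{AMS 2020 subject classifications.} 60K37, 82B44, 82D60.
\end{abstract}

\setcounter{section}{-1}

\section{Outline}

Section~\ref{s:model} contains the model, the two theorems, and a comparison with earlier work. Section~\ref{s:key} states three propositions, on \emph{moving a source}, on \emph{persistence} and on the \emph{entropy of the height}. In Section~\ref{s:thm} the theorems are derived from them. The propositions are proved in Sections~\ref{s:shift}, \ref{s:pers} and \ref{s:ent}, respectively. Apart from textbook inequalities, the paper is self-contained.

\section{Model and main theorems}\label{s:model}

\subsection{Model}

\noindent{\bf Paths.}
Consider a self-avoiding path on $\Z^2$ that starts at the origin, steps up, down or right, and stops after its $N$-th step to the right. It is determined by the heights $S_1,\dots,S_N$ of its horizontal bonds. Put $S_0=0$. If each vertical step has weight $q\in(0,1)$ and a vertical force $\theta$ with $|\theta|<\log(1/q)$ acts on the endpoint, then the increments of $S$ have law
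\begin{equation}\label{sos}
k(x)\propto q^{|x|}e^{\theta x},\qquad x\in\Z.
\end{equation}
More generally, we allow any law $k$ on $\Z$ with the following property.
\begin{itemize}
\item[(K)] $k$ is positive and log-concave, and there are $0<q_0\le q_1<1$ such that $k(x+1)/k(x)$ and $k(-x-1)/k(-x)$ lie in $[q_0,q_1]$ for all $x\ge0$.
\end{itemize}

\noindent{\bf Disorder.}
The horizontal bond in column $t$ at height $y$ carries a random weight $w_t(y)$. We write $\P$ for the law of $w$ and assume the following.
\begin{itemize}
\item[(W)] The weights are independent, and the law of $w_t(y)$ does not depend on $y$. There is a $\kappa>1$ such that $\kappa^{-1}\le w_t(y)\le\kappa$ and $\Var w_t(y)\ge\kappa^{-1}$ for all $t,y$.
\end{itemize}
The law of $w_t(y)$ may depend on $t$ in an arbitrary way.

\medskip\noindent{\bf Polymer measure.}
The polymer measure, and the joint law of the disorder and the path, are
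\begin{equation}
P_N^w(S)=\frac1{Z_N}\prod_{t=1}^N k(S_t-S_{t-1})\,w_t(S_t),\qquad \bP(dw,dS)=\P(dw)\,P_N^w(dS),
\end{equation}
where $Z_N$ is the partition function. For $\gamma\in\Z^N$ and $W>0$, let
\[
\cT_W(\gamma)=\{|S_t-\gamma_t|\le W\text{ for all }1\le t\le N\}
\]
be the event that the path stays in the \emph{tube} of width $W$ around $\gamma$.

\medskip\noindent{\bf The copolymer.}
Fix a sequence $\omega\in\{A,B\}^{\mathbb N}$ of monomer types, attached to the horizontal bonds. Let $\Omega(t,y)$ be independent droplets, equal to $A$ (oil) with probability $p\in(0,1)$ and to $B$ (water) otherwise. The interaction used by den Hollander and P\'etr\'elis \cite{dHP} gives
\begin{equation}\label{cop}
w_t(y)=\exp\Big[\big(\beta1\{\omega_t=B\}-\alpha1\{\omega_t=A\}\big)\,1\{\Omega(t,y)=B\}\Big].
\end{equation}
If $\alpha\ge|\beta|>0$, then (W) holds with a $\kappa$ that does not depend on $\omega$.

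\subsection{Superdiffusivity}

\begin{theorem}[superdiffusivity]\label{t:main}
Assume {\rm(K)} and {\rm(W)}. For every $\eta>0$ there are $\eps>0$ and $N_0$, depending only on $\eta,q_0,q_1,\kappa$, such that
\[
\bP\big(\cT_{N^{1/2+\eps}}(\gamma)\big)\le\eta\qquad\text{for all }N\ge N_0\text{ and }\gamma\in\Z^N .
\]
\end{theorem}

Thus the wandering exponent
\[
\xi=\inf\Big\{\xi'\colon \lim_{N\to\infty}\bP\big(\max_{t\le N}|S_t|\le N^{\xi'}\big)=1\Big\}
\]
is strictly larger than $\frac12$, and it remains so after any deterministic centering. Moreover, $\max_t|S_t|/N^{1/2+o(1)}\to\infty$ in probability, whatever the term $o(1)$. The theorem applies to the copolymer \eqref{cop} for every sequence $\omega$, every $p\in(0,1)$, all $\alpha\ge|\beta|>0$ and all $q,\theta$ in \eqref{sos}.

The main step is a lower bound on the fluctuations of the free energy.

\begin{theorem}[strict Wehr--Aizenman inequality]\label{t:AW}
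Assume {\rm(K)} and {\rm(W)}. For every $\eta>0$ there are $\eps>0$ and $N_0$, depending only on $\eta,q_0,q_1,\kappa$, with the following property. Let $N\ge N_0$, let $W\in[\sqrt N,N]$ be an integer, let $\gamma\in\Z^N$ and let $\cI\subset\R$ be an interval. If
\[
\bP\big(\cT_W(\gamma)\cap\{\log Z_N\in\cI\}\big)\ge\eta,
\qquad\text{then}\qquad |\cI|^2\ge N^{1+\eps}/W .
\]
\end{theorem}

If $\log Z_N$ fluctuates on scale $N^\chi$, then this reads $2\chi+\xi>1$.

\subsection{Discussion}

\noindent{\bf The question.}
In \cite{dHP} the free energy of a copolymer among large droplets is expressed by a variational formula. The authors observe that the directed polymer with bulk disorder is the version of their model with droplets of monomer size. They recall the prediction that this polymer is superdiffusive, and ask how far the path travels vertically in their own model. The prediction goes back to Huse and Henley \cite{HH}, and the expected values are $\xi=\frac23$ and $\chi=\frac13$ \cite{HHF}. See \cite{C} for background. Theorem~\ref{t:main} proves superdiffusivity for partially directed paths and monomer-size droplets.

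\medskip\noindent{\bf Earlier work.}
The value $\frac23$ is known for integrable models \cite{J,BQS,S}. For general disorder, Wehr and Aizenman \cite{WA} obtained $2\chi+\xi\ge1$ (see also \cite{NP,Pi}). To deduce $\xi>\frac12$ from this, one has to bound the cost of a change of direction, that is, the curvature of the limit shape. In continuous space such a bound follows from invariance under shears or rotations, and it leads to $\xi\ge\frac35$ \cite{W,Pe,BTV}. Recent work on rotation-invariant models includes \cite{BSS,AB}, and sharp variance bounds proposed for planar random metrics are discussed in \cite{X2}. On the lattice, Licea, Newman and Piza \cite{LNP} obtained $\frac35$ for a weaker notion of wandering exponent, based on near-optimal paths. A power-law gain over diffusivity for a different object, the right edge of critical oriented percolation, is proved in \cite{X3}.

We know of no earlier proof of $\xi>\frac12$ in a prescribed direction for a non-integrable lattice polymer with bounded independent disorder at a fixed temperature. In our setting a limit shape need not even exist, since the columns are not identically distributed.

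\medskip\noindent{\bf Method.}
Proposition~\ref{p:shift} shows that moving the starting point by $W$ changes $\log Z_N$ by at most order $\sqrt W$. A polymer confined to width $W$ therefore has $|\cI|^2\le CW$. Together with the classical bound $|\cI|^2\ge cN/W$, this gives only $\xi\ge\frac12$. The classical bound treats the height $S_t$ as uniform on the tube, even when the environment to the left or to the right of column $t$ is known. We show that one of these two halves always carries order $\log N$ of information on $S_t$.

Several ideas come from elsewhere. The martingale bound in Section~\ref{s:thm} is that of \cite{WA,NP}. The random cut in Section~\ref{s:shift} is a version of the competition interface \cite{FP}, in the positive-temperature form of \cite{GRSY}. Insertion of sites along a competition interface, as a tool for computing variances, appears at zero temperature in \cite{X1}. For the KPZ equation on a torus, whose profiles are Brownian, the overlap of two polymers sharing half of the environment is estimated in \cite{DGK}. Proposition~\ref{p:ent} is a weak substitute for that estimate which needs no knowledge of the law of the profiles.

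\medskip\noindent{\bf What is not proved.}
Our $\eps$ is not explicit and is far from the expected value $\frac16$. We do not treat the diverging droplet size of \cite{dHP}, monomers on vertical bonds, or a fixed total number of steps. Steps of bounded range are excluded too, because we rely on the Lipschitz bound \eqref{lip} below.

\section{Key ingredients}\label{s:key}

Constants $c,C>0$ may change from line to line and depend only on $q_0,q_1,\kappa$. We write $C_\eta$ if they also depend on $\eta$, and $f\asymp f'$ if $cf'\le f\le Cf'$. The mean of $w_t(y)$ is $\bar w_t$.

\subsection{Moving a source}

Let $G_t(y)$ be the partition function of the path started at height $y$ after column $t$:
\[
G_N\equiv1,\qquad G_{t-1}(x)=\sum_y k(y-x)\,w_t(y)\,G_t(y).
\]
Then $Z_N=G_0(0)$. The function $G_t$ is stationary in $y$, takes values in $[\kappa^{-N},\kappa^N]$ and depends only on the columns $>t$. By (K),
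\begin{equation}\label{lip}
q_0\le G_t(y+1)/G_t(y)\le 1/q_0 .
\end{equation}
A \emph{source} is a non-zero summable function $a\colon\Z\to[0,\infty)$. Put $\langle a,G\rangle=\sum_ya(y)G(y)$ and $(\tau a)(y)=a(y-1)$. We write $a\prec b$ if every point in the support of $a$ is smaller than every point in the support of $b$. For two sources $a,b$ and $0\le t<N$, define
\[
M=\frac{\langle b,G_t\rangle}{\langle a+b,G_t\rangle},\qquad
\cD(a,b)=\E\log\langle a+\tau b,G_t\rangle-\E\log\langle a+b,G_t\rangle .
\]

\begin{proposition}\label{p:shift}
{\rm(i)} For all sources, $\cD(a,b)\le C\,\E[M(1-M)]$. The same holds with $\tau^{-1}$ in place of $\tau$.\\
{\rm(ii)} If $a\prec b$ and both are supported in an interval of length $s$, then
\[
\cD(a,b)\ge c\,\E[M(1-M)]-C\Big(\frac{s}{N-t}\Big)^{1/3}.
\]
\end{proposition}

In effect, moving a source by one site adds a Gaussian variable to its free energy relative to another source. Let $\cN$ be an independent standard Gaussian, and put
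\[
O_d=\log\langle a,G_t\rangle-\log\langle\tau^db,G_t\rangle,\qquad d\in\Z.
\]

\begin{corollary}\label{c:gauss}
{\rm(i)} For $0<\lambda<1$ and $d\in\Z$, $\ \E e^{\lambda O_d}\le e^{C\lambda^2|d|}\,\E e^{\lambda O_0}$.\\
{\rm(ii)} There is a $\sigma\in(0,1)$ such that, if $a\prec b$, $d\ge1$, and $a$ and $\tau^db$ are supported in an interval of length $s$, then
\[
\E(O_d)_+\ge\E\big(O_0+\sigma\sqrt d\,\cN\big)_+-\log2-Cd\Big(\frac s{N-t}\Big)^{1/3}.
\]
{\rm(iii)} The stationary sequence $\Lambda_u=\log\langle\tau^ua,G_t\rangle$ satisfies $\E\max_{|u|\le r}|\Lambda_u-\Lambda_0|\le C\sqrt r$.
\end{corollary}

\begin{proof}
Put $f_d(x)=\E\log(1+e^{O_d+x})$. By stationarity, $f_{d+1}(x)-f_d(x)=\cD(e^xa,\tau^db)$. Moreover, $f_d''(x)=\E[M(1-M)]$ for this pair of sources.

(i) For $d\ge0$, Proposition~\ref{p:shift}(i) gives $f_{d+1}\le f_d+Cf_d''$. Multiply by $e^{-\lambda x}$ and integrate over $x\in\R$. We have $\int e^{-\lambda x}f_d''=\lambda^2\int e^{-\lambda x}f_d$, and $\int e^{-\lambda x}f_d$ equals $\E e^{\lambda O_d}$ times a finite constant depending only on $\lambda$. Hence $\E e^{\lambda O_{d+1}}\le(1+C\lambda^2)\E e^{\lambda O_d}$. For negative $d$, use $\tau^{-1}$.

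(ii) Since $|f_d'''|\le f_d''$, Taylor's formula gives
\[
\E f_d(x+\sigma\cN)-f_d(x)\le\tfrac12\sigma^2\,\E[\cN^2e^{\sigma|\cN|}]\,f_d''(x).
\]
For small $\sigma$, Proposition~\ref{p:shift}(ii) therefore yields
\[
f_{d'+1}(x)\ge\E f_{d'}(x+\sigma\cN)-C\big(s/(N-t)\big)^{1/3},\qquad 0\le d'<d,\ x\in\R.
\]
Iterate, and use $x_+\le\log(1+e^x)\le x_++\log2$.

(iii) Take $b=a$. Then $O_d=\Lambda_0-\Lambda_d$, and $O_{-d}$ has the law of $-O_d$. Part (i) with $\lambda=1/(2\sqrt{|d|})$ gives $\E O_d^4\le Cd^2$. By dyadic chaining,
\[
\E\max_{|u|\le2^n}|\Lambda_u-\Lambda_0|\le C\sum_{j\le n}(2^{n-j}4^j)^{1/4}\le C2^{n/2}.\qedhere
\]
\end{proof}

\subsection{Persistence}

The profile $g=\log G_t$ is unlikely to stay low at many well separated distances.

\begin{proposition}\label{p:pers}
There are $\delta,c_*\in(0,1)$ and $\Gamma_0\geq 8$ such that the following holds for large $N$ and all $t\le N/2$. If $N^{1/100}\le s_1<\dots<s_J\le N^{1/40}$ are integers with $s_{j+1}\ge\Gamma_0s_j$, then
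\[
\P\big(g(s_j)-g(0)\le\delta\sqrt{s_j}\ \text{ for all }j\big)\le2(1-c_*)^J+CN^{-1/200}.
\]
\end{proposition}

\subsection{Entropy of the height}

Fix $t\ge1$. Let $e^{h(y)}$ be the total weight of the paths $(S_1,\dots,S_t)$ with $S_t=y$, leaving out the last factor $w_t(y)$. Then $h$ depends only on the columns $<t$, while $g=\log G_t$ depends only on the columns $>t$, and
\begin{equation}\label{nu}
\nu_t(y):=P_N^w(S_t=y)=e^{h(y)}\,w_t(y)\,e^{g(y)}/Z_N .
\end{equation}

\begin{proposition}\label{p:ent}
For every $\eta>0$ there is an $\eps>0$ such that the following holds for large $N$, all $1\le t\le N/2$ and all integers $W\in[\sqrt N,N]$. Let $\cG$ be an event with $\bP(\cG)\ge\eta$ on which $S_t$ lies in a given interval of $2W+1$ sites. Then the conditional Shannon entropies under $\bQ=\bP(\,\cdot\mid\cG)$ satisfy
\[
\min\big\{H(S_t\mid h),\,H(S_t\mid g)\big\}\le\log(2W+1)-\eps\log N .
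\]
\end{proposition}

\section{Proof of Theorems~\ref{t:main} and \ref{t:AW}}\label{s:thm}

\subsection{Proof of Theorem~\ref{t:AW} subject to Proposition~\ref{p:ent}}

Let $\cG=\cT_W(\gamma)\cap\{\log Z_N\in\cI\}$. Let $\Xi$ be $\log Z_N$ truncated to the interval obtained by extending $\cI$ by $2\log\kappa$ at both ends. Then $\Var\Xi\le(|\cI|+4\log\kappa)^2$, and $\Xi$ is non-decreasing in each weight.

Let $\cF_t$ be generated by the columns $<t$, and put
\[
\xi_t(y)=\E\big[\Xi\,(w_t(y)-\bar w_t)\mid\cF_t\big],\qquad \mu_t(y)=\bP(\cG,\ S_t=y\mid\cF_t).
\]
The variables $\xi_t(y)(w_t(y)-\bar w_t)$ are centered and orthogonal. Bessel's inequality gives
\begin{equation}\label{bessel}
\sum_{t,y}\E\,\xi_t(y)^2\le\kappa^2\Var\Xi .
\end{equation}
Replace $w=w_t(y)$ by an independent copy $w'$, and let $\Xi'$ be the new value of $\Xi$. This multiplies $Z_N$ by $1+(w'/w-1)\nu_t(y)\in[\kappa^{-2},\kappa^2]$. Hence
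\[
(w-w')(\Xi-\Xi')\ge c\,(w-w')^2\,\nu_t(y)\,1\{\log Z_N\in\cI\}.
\]
The left-hand side has conditional mean $2\xi_t(y)$. The average of $(w-w')^2$ over $w'$ is at least $\kappa^{-1}$. Therefore $\xi_t(y)\ge c\,\mu_t(y)$.

Next, $\mu_t(y)=\bP(\cG\mid\cF_t)\,\bQ(S_t=y\mid\cF_t)$. Two applications of Jensen's inequality give
\begin{align*}
\E\sum_y\mu_t(y)^2&=\bP(\cG)\,E_\bQ[\mu_t(S_t)]\\
&\ge\bP(\cG)\exp\big[E_\bQ\log\bP(\cG\mid\cF_t)-H(S_t\mid\cF_t)\big]\ge\eta^2e^{-H(S_t\mid h)} .
\end{align*}
So $\Var\Xi\ge c\eta^2\sum_te^{-H(S_t\mid h)}$. Revealing the columns from right to left instead gives the same bound with $g$ in place of $h$. Adding the two bounds and using Proposition~\ref{p:ent}, we get
\[
(|\cI|+4\log\kappa)^2\ge c\eta^2N^{1+\eps}/W .
\]
Since $W\le N$, the theorem follows with $\eps/2$ in place of $\eps$. \qed

\subsection{Proof of Theorem~\ref{t:main}}

Let $W$ be an integer with $\bP(\cT_W(\gamma))\ge\eta$. We claim that there is an interval $\cI$ with
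\begin{equation}\label{conc}
|\cI|\le C_\eta\sqrt W,\qquad \bP\big(\cT_W(\gamma)\cap\{\log Z_N\in\cI\}\big)\ge c\eta^5 .
\end{equation}
For $W\in[\sqrt N,N]$ and large $N$, Theorem~\ref{t:AW} then gives $C_\eta^2W^2\ge N^{1+\eps'}$, where $\eps'$ depends only on $\eta,q_0,q_1,\kappa$. This fails for $W=\lceil N^{1/2+\eps}\rceil$ with $\eps=\eps'/3$, which proves the theorem.

To prove \eqref{conc}, let $T_x=\log G_0(x)$, and let $T_x^\circ$ be the same quantity restricted to paths in the tube translated by $x$. For $x\in(2W+1)\Z$ these tubes are disjoint, so the $T_x^\circ$ are i.i.d. The events
\[
E_x=\{T_x^\circ\ge T_x+\log(\eta/2)\}
\]
have a common probability, which is at least $\eta/2$. By the Cauchy--Schwarz inequality, among $\lceil4/\eta\rceil$ consecutive points of $(2W+1)\Z$ there are $x\ne x'$ with $\P(E_x\cap E_{x'})\ge\eta^2/8$. Corollary~\ref{c:gauss}(iii) gives $\E|T_x-T_{x'}|\le C_\eta\sqrt W$. Hence, for some $L\le C_\eta\sqrt W$,
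\begin{equation}\label{pair}
\P\big(E_x,\ |T_x^\circ-T_{x'}^\circ|\le L\big)\ge\eta^2/16 .
\end{equation}

Partition $\R$ into consecutive intervals $\cI_i$ of length $L$, and put
\[
\rho_i=\P(T_0^\circ\in\cI_{i-1}\cup\cI_i\cup\cI_{i+1}).
\]
Split \eqref{pair} according to the interval that contains $T_x^\circ$. By independence, the indices with $\rho_i\le\eta^2/32$ contribute at most $\eta^2/32$. There are at most $96/\eta^2$ other indices. So $\P(E_0,\,T_0^\circ\in\cI_i)\ge c\eta^4$ for some $i$. On this event the tube has polymer measure at least $\eta/2$, and $\log Z_N\in\cI_i+[0,\log(2/\eta)]$. This proves \eqref{conc}. \qed

\section{Proof of Proposition~\ref{p:shift}}\label{s:shift}

Call the starting column $t_0$, and put $n=N-t_0$, $\cZ=\langle a+b,G_{t_0}\rangle$ and $\widetilde G_t=w_tG_t$. We follow the two sources through the columns, and in each column we allot every site at random to one of them. Step~1 expresses $\cD(a,b)$ through the errors made in doing so. Step~2 bounds these errors from above, and Steps~3--4 bound them from below.

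\subsection{Step 1: random splitting}

Let $U_t$ be independent uniform variables on $(0,1)$, from now on included in $\E$. Put $(Kf)(y)=\sum_xf(x)k(y-x)$ and $(a_{t_0},b_{t_0})=(a,b)$. For $t>t_0$, define
\[
\bar a=Ka_{t-1},\qquad \bar b=Kb_{t-1},\qquad F_t=\bar a+\bar b,\qquad \pi_t=\bar b/F_t,\qquad \sigma_t(y)=1\{\pi_t(y)>U_t\},
\]
and
\[
a_t=w_tF_t(1-\sigma_t),\qquad b_t=w_tF_t\,\sigma_t .
\]
The function $F_t$ does not depend on the $U$'s, and $\langle a_t+b_t,G_t\rangle=\cZ$ for all $t$. Write $E_t$ and $\Var_t$ for the mean and the variance over $U_t$ alone, and put
\[
L_t[\phi]=\sum_y\sigma_t(y)F_t(y)\phi(y).
\]

Given the weights, $M_t=\langle b_t,G_t\rangle/\cZ$ is a $[0,1]$-valued martingale that starts at $M$, and $M_t=L_t[\widetilde G_t]/\cZ$ for $t>t_0$. With $v_t=\E\Var_t(M_t)$, we therefore have
\begin{equation}\label{sumv}
\sum_{t=t_0+1}^Nv_t=\E[M(1-M)]-\E[M_N(1-M_N)] .
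\end{equation}

Put $\nabla\phi(y)=\phi(y+1)-\phi(y)$ and
\[
\widehat\cZ_t=\sum_yF_t(y)\,\widetilde G_t(y+\sigma_t(y))=\cZ+L_t[\nabla\widetilde G_t].
\]
Since $K$ commutes with $\tau$, we have $\langle a_{t-1}+\tau b_{t-1},G_{t-1}\rangle=E_t\widehat\cZ_t$. Since $G_N\equiv1$, we also have $\langle a_N+\tau b_N,G_N\rangle=\cZ$. Telescoping gives
\begin{equation}\label{tele}
\cD(a,b)=\sum_{t=t_0+1}^N(\cJ_t+\cK_t),
\end{equation}
where
\[
\cJ_t=\E\big[\log E_t\widehat\cZ_t-\log\widehat\cZ_t\big],\qquad
\cK_t=\E\big[\log\widehat\cZ_t-\log\langle a_t+\tau b_t,G_t\rangle\big].
\]
By \eqref{lip} and (W), $\widehat\cZ_t\asymp\cZ$. A second-order expansion of the logarithm thus yields
\begin{equation}\label{jensen}
\cJ_t\asymp\E\big[\cZ^{-2}\Var_tL_t[\nabla\widetilde G_t]\big],
\qquad\text{whereas}\qquad
v_t=\E\big[\cZ^{-2}\Var_tL_t[\widetilde G_t]\big].
\end{equation}

We claim that
\begin{equation}\label{sign}
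\cK_t\le0,\qquad\text{with equality if $\sigma_t$ is a.s.\ non-decreasing.}
\end{equation}
Indeed, $\sigma_t$ and $c_y=F_t(y)G_t(y+\sigma_t(y))$ are independent of $w_t$, and
\[
\widehat\cZ_t=\sum_yc_y\,w_t(y+\sigma_t(y)),\qquad \langle a_t+\tau b_t,G_t\rangle=\sum_yc_y\,w_t(y).
\]
If $y\mapsto y+\sigma_t(y)$ is injective, then the two sums have the same law. In general, group the sites $y$ according to the value of $y+\sigma_t(y)$. In each group choose a representative with probability proportional to $c_y$, and in the second sum give all members of the group the weight of the representative. The resulting sum has the law of $\widehat\cZ_t$, and its average over the choices is the second sum. Jensen's inequality gives \eqref{sign}.

\subsection{Step 2: upper bound}

The variables $\sigma_t(y)$, $y\in\Z$, are non-increasing functions of $U_t$, so their covariances are non-negative. Moreover, $|\nabla\widetilde G_t|\le C\widetilde G_t$. By \eqref{jensen}, $\cJ_t\le Cv_t$. Now \eqref{sumv}, \eqref{tele} and \eqref{sign} prove part (i) for $\tau$. The statement for $\tau^{-1}$ follows by the reflection $y\mapsto-y$, which preserves (K) and (W).

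\subsection{Step 3: lower bound in a single column}

From now on $a\prec b$. Suppose that $a_{t-1}$ is supported in $(-\infty,i]$ and $b_{t-1}$ in $[i+1,\infty)$. Log-concavity of $k$ implies that $\pi_t$ is non-decreasing. Hence $\sigma_t(y)=1\{y>I\}$ for some $I\in\Z\cup\{\pm\infty\}$. By induction, the supports are ordered in every column, and $\cK_t=0$. We now show that
\begin{equation}\label{lower}
\cJ_t\ge c\,v_t .
\end{equation}
Both sides receive no contribution when $a_{t-1}$ or $b_{t-1}$ vanishes, so assume that neither does. By (K),
\begin{equation}\label{decay}
\frac{\bar a(y+1)}{\bar a(y)}\in[q_0,q_1]\quad(y\ge i),\qquad\qquad
\frac{\bar b(y)}{\bar b(y+1)}\in[q_0,q_1]\quad(y\le i).
\end{equation}

Write $P$ and $E$ for probability and mean over $U_t$, so that $P(I<y)=\pi_t(y)$. For bounded $\phi$, we have $L_t[\phi]=\ell(I)$ with $\ell(y)=\sum_{x>y}F_t(x)\phi(x)$. Put
\begin{align*}
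\Delta_y^+&=\ell(y)-E[\ell(I)\mid I>y]=\frac1{P(I>y)}\sum_{x>y}\bar a(x)\phi(x),\\
\Delta_y^-&=E[\ell(I)\mid I<y]-\ell(y)=\frac1{P(I<y)}\sum_{x\le y}\bar b(x)\phi(x).
\end{align*}
Reveal first whether $I<i$, $I=i$ or $I>i$, and call the three probabilities $p_-,p_0,p_+$. This contributes
\[
p_+p_0(\Delta_i^+)^2+p_-p_0(\Delta_i^-)^2+p_+p_-(\Delta_i^++\Delta_i^-)^2
\]
to the variance of $\ell(I)$. By \eqref{decay},
\[
\frac{p_0}{p_+p_-}=\frac{\bar a(i)\,\bar b(i+1)}{\bar a(i+1)\,\bar b(i)}-1\asymp1 .
\]
In particular $\max\{p_+,p_-\}\ge c$, and the above contribution is $\asymp p_+p_-[(\Delta_i^+)^2+(\Delta_i^-)^2]$.

Next, reveal the indicators $1\{I=y\}$ one at a time, moving away from $i$. The step at $y$ contributes a multiple of $(\Delta_y^+)^2$ if $y>i$, and a multiple of $(\Delta_y^-)^2$ if $y<i$. Altogether,
\begin{equation}\label{diag}
\Var_tL_t[\phi]\asymp\sum_{y\ge i}m_y^+\Big(\sum_{x>y}\bar a(x)\phi(x)\Big)^2+\sum_{y\le i}m_y^-\Big(\sum_{x\le y}\bar b(x)\phi(x)\Big)^2,
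\end{equation}
with coefficients $m_y^\pm\ge0$ that depend only on $\pi_t$ and $i$.

We compare \eqref{diag} for $\phi=\nabla\widetilde G_t$ and for $\phi=\widetilde G_t$ term by term. For $y\ge i$, summation by parts gives
\[
\sum_{x>y}\bar a(x)\nabla\widetilde G_t(x)=-\bar a(y+1)\,\widetilde G_t(y+1)+\sum_{x\ge y+2}\big(\bar a(x-1)-\bar a(x)\big)\widetilde G_t(x).
\]
Let $-\Sigma_0$ and $\Sigma_1$ be the two terms on the right with $G_t$ in place of $\widetilde G_t$. The second moment of the right-hand side over $w_t$ is at least
\[
\bar w_t^2(\Sigma_1-\Sigma_0)^2+\kappa^{-1}\Sigma_0^2\ \ge\ c\,(\Sigma_0+\Sigma_1)^2\ \ge\ c\Big(\sum_{x>y}\bar a(x)G_t(x)\Big)^2,
\]
where the last inequality uses \eqref{decay}. For $y\le i$, the same argument applies to
\[
\sum_{x\le y}\bar b(x)\nabla\widetilde G_t(x)=\bar b(y)\,\widetilde G_t(y+1)-\sum_{x\le y}\big(\bar b(x)-\bar b(x-1)\big)\widetilde G_t(x).
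\]
Finally, $\widetilde G_t\asymp G_t$ and $\cZ\asymp\langle F_t,G_t\rangle$, and neither $G_t$ nor $F_t$ depends on $w_t$. Averaging over $w_t$ first in \eqref{jensen} therefore proves \eqref{lower}.

\subsection{Step 4: the two sources merge}

By \eqref{sumv}, \eqref{tele} and \eqref{lower}, part (ii) will follow once we show that
\begin{equation}\label{merge}
\E[M_N(1-M_N)]\le C(s/n)^{1/3}.
\end{equation}

Consider the polymer started from the source $a+b$. In this step $\nu_t=F_t\widetilde G_t/\cZ$ denotes the law of its height in column $t$. Let $\bar\pi_t(y)$ be the average of $\sigma_t(y)$ over all the $U$'s. By linearity, $\bar\pi_t(y)$ is the probability that this polymer started in the support of $b$, given that $S_t=y$. It is non-decreasing in $y$, it depends only on the columns $<t$, and $M=\sum_y\nu_t(y)\bar\pi_t(y)$. Put
\[
\Theta_t=\sum_y\nu_t(y)\,|\bar\pi_t(y)-M| .
\]
By the Markov property and Jensen's inequality, $\Theta_t$ is non-increasing in $t$. Since $\sigma_N$ is monotone, the average of $M_N(1-M_N)$ over the $U$'s equals
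\[
\sum_{y,y'}\nu_N(y)\nu_N(y')\big(\bar\pi_N(y)-\bar\pi_N(y')\big)_+\le\Theta_N .
\]
So it suffices to bound $\E\,\Theta_N$.

For $m\in(0,1)$, let $I_t(m)$ be the half-integer such that $\bar\pi_t(y)>m$ exactly when $y>I_t(m)$, if there is one. For $R\ge1$, put
\[
\zeta_t^m(y)=\operatorname{sign}(y-I_t(m))\,1\{|y-I_t(m)|\le R\},
\]
and put $\zeta_t^m=0$ if $I_t(m)$ does not exist. The variables $\zeta_t^m(y)(w_t(y)-\bar w_t)$ are orthogonal, so
\begin{equation}\label{cs}
\sum_{t,y}\int_0^1\E\big[\zeta_t^m(y)\,(w_t(y)-\bar w_t)\,1\{M>m\}\big]\,dm\le C\sqrt{nR}.
\end{equation}

To bound a single term from below, replace $w=w_t(y)$ by an independent copy $w'$. Then $M$ becomes $M'$, where
\[
M'-M=\frac{(w'/w-1)\,\nu_t(y)\,(\bar\pi_t(y)-M)}{1+(w'/w-1)\,\nu_t(y)},
\]
and $M,M'$ lie on the same side of $\bar\pi_t(y)$. For $m$ strictly between $M$ and $M'$, the point $I_t(m)$ exists and lies between $I_t(M)$ and $I_t(M')$, and
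\[
\zeta_t^m(y)\,(w-w')\big(1\{M>m\}-1\{M'>m\}\big)=|w-w'|\,1\{|y-I_t(m)|\le R\}.
\]
For almost every other $m$ the left-hand side vanishes. By symmetry between $w$ and $w'$, the $(t,y)$-term in \eqref{cs} is therefore at least
\begin{align*}
&\E\Big[|w-w'|\,|M-M'|\,\big(\tfrac12-1\{|y-I_t(M)|>R\}\big)\Big]\\
&\qquad\ge c\,\E\big[\nu_t(y)|\bar\pi_t(y)-M|\big]-\frac CR\,\E\big[\nu_t(y)\,(\bar\pi_t(y)-M)\,(y-I_t(M))\big].
\end{align*}
(If $\bar\pi_t$ is constant, all these integrands are zero.)

Summed over $y$, the last integrand equals $M(1-M)$ times the difference between the mean heights in column $t$ of the polymers started from $b$ and from $a$. By log-concavity of $k$, the mean height is non-decreasing in the starting point. The difference is thus at most that for the two endpoints of the interval of length $s$. By stationarity, the latter has expectation $s$. Hence \eqref{cs} gives
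\[
n\,\E\,\Theta_N\le\sum_t\E\,\Theta_t\le C\sqrt{nR}+Cns/R .
\]
The choice $R=(ns^2)^{1/3}$ proves \eqref{merge}. \qed

\section{Proof of Proposition~\ref{p:pers}}\label{s:pers}

We move a base point from $s_J$ down to $0$ and compare it with the points that it has already passed. Put $s_0=1$ and
\[
O_j(x)=g(x)-\log\sum_{i\ge j}e^{g(s_i)-\delta\sqrt{s_i}},\qquad O_j^-=O_j(s_j-1),\qquad O_j^+=O_j(s_{j-1}-1).
\]
By \eqref{lip}, for large $N$,
\begin{equation}\label{trunc}
O_j^-\le2\delta\sqrt{s_j}\quad(j\le J),\qquad\qquad O_j^-\le O_{j+1}^+\quad(j<J).
\end{equation}

\noindent{\bf One scale.}
By stationarity, $O_j^-$ and $O_j^+$ have the laws of the variables $O_0$ and $O_d$ in Corollary~\ref{c:gauss}. Here $a$ is a point mass at $s_j-1$, the source $b$ is supported on $\{s_j,\dots,s_J\}$, and $d=s_j-s_{j-1}\in[s_j/2,s_j]$. For $\lambda\in(0,\frac12)$, put
\[
\varphi(x)=e^{\lambda x}-\lambda x_+\ \ge\ \min\{1,e^{\lambda x}\}.
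\]
Parts (i) and (ii) of the corollary give, for large $N$,
\begin{equation}\label{onescale}
\E\,\varphi(O_j^+/\sqrt{s_j})\le\E\,\Phi(O_j^-/\sqrt{s_j})+N^{-1/200},
\end{equation}
where
\[
\Phi(x)=e^{C\lambda^2+\lambda x}-\lambda\,\E\big(x+\sigma\cN/\sqrt2\big)_+ .
\]
Let $c_1=\E(-1+\sigma\cN/\sqrt2)_+\in(0,1)$ and $\delta=c_1/4$. On $[-1,2\delta]$ we have $\Phi\le e^{C\lambda^2+\lambda c_1/2}-\lambda c_1$, and on $(-\infty,-1]$ we have $\Phi\le e^{C\lambda^2-\lambda}$. Fixing $\lambda$ small, we find a $c_*\in(0,1)$ such that
\[
\Phi(x)\le\bar\Phi(x):=\min\{(1-c_*)^2,\,2e^{\lambda x}\}\qquad\text{for }x\le2\delta .
\]

\noindent{\bf Iteration.}
Choose $\Gamma_0\ge8$ with $2(1-c_*)^{\sqrt{\Gamma_0}-2}\le1$. Then
\[
\bar\Phi(\rho x)\le(1-c_*)\,\varphi(x)\qquad\text{for all }x\in\R,\ \rho\ge\sqrt{\Gamma_0}.
\]
To see this, use the first term in $\bar\Phi$ when $e^{\lambda x}\ge1-c_*$, and the second term otherwise. Since $\bar\Phi$ is non-decreasing, \eqref{trunc} and \eqref{onescale} show that $e_j=\E\,\varphi(O_j^+/\sqrt{s_j})$ satisfies
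\[
e_j\le(1-c_*)\,e_{j+1}+N^{-1/200}\quad(j<J),\qquad e_J\le1-c_*+N^{-1/200}.
\]
Hence $e_1\le(1-c_*)^J+CN^{-1/200}$. On the event in the proposition we have $O_1^+\ge-\log J$, and so $\varphi(O_1^+/\sqrt{s_1})\ge\frac12$ for large $N$. Markov's inequality completes the proof. \qed

\section{Proof of Proposition~\ref{p:ent}}\label{s:ent}

Write $Y=S_t$, and let
\[
\Lambda_u=\log\sum_ye^{h(y)+g(y+u)}
\]
be the free energy obtained when the two halves of the environment are displaced by $u$. Since $h$ and $g$ are independent under $\bP$, Corollary~\ref{c:gauss}(iii) applies to $\Lambda$ with $a=e^h$. It also holds under $\bQ\le\eta^{-1}\bP$, with a constant $C_\eta$.

The plan is as follows. If both entropies are nearly maximal, then most digits of $Y$ are nearly uniform (Step~1). This forces $\Lambda$ to be nearly linear on most scales (Step~2). Since $\Lambda$ is at most diffusive, it must then be nearly constant, so that $g$ stays low to the right of $Y$ (Step~3). By Proposition~\ref{p:pers} such points are rare, so $g$ does reveal information on $Y$ (Step~4).

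We use large integers $\ell,m,\Gamma$ and a small $\eps_1>0$. They are chosen in this order in Step~4 and do not depend on $N$. Call $j$ a \emph{level} if $N^{1/100}\le\Gamma^j\le N^{1/50}$, and let $J$ be the number of levels. For large $N$,
\begin{equation}\label{levels}
\frac{\log N}{200\log\Gamma}\le J\le1+\frac{\log N}{100\log\Gamma}.
\end{equation}
It therefore suffices to derive a contradiction from
\begin{equation}\label{contra}
\min\big\{H(Y\mid h),\,H(Y\mid g)\big\}\ge\log(2W+1)-\eps_1J .
\end{equation}
All entropies and total variation distances below refer to $\bQ$.

\subsection{Step 1: most digits are nearly uniform}

The sequence $\Lambda$ is stationary under $\bP$ but not under $\bQ$. To deal with this we use a random origin. Let $n$ be one more than the largest level. Let $V$ be uniform on $\{0,\dots,\Gamma^n-1\}$, independent of the disorder and the path, and put $g^*=g(\cdot-V)$. Under $\bP$, the variable $V$ is independent of $(h,g^*)$. The relative entropy of $\bQ$ with respect to $\bP$ is at most $\log(1/\eta)$. Hence
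\begin{equation}\label{HV}
H(V\mid h,g^*)\ge n\log\Gamma-\log(1/\eta).
\end{equation}

Let $(X,\mathcal A)$ be any of the three pairs $(Y,h)$, $(Y,g)$, $(V,(h,g^*))$. Define the entropy deficit of the $j$-th digit by
\[
d_j=\log\Gamma-H\big(\lfloor X/\Gamma^j\rfloor\ \big|\ \lfloor X/\Gamma^{j+1}\rfloor,\ \mathcal A\big)\ \ge0 .
\]
The chain rule gives
\[
H(X\mid\mathcal A)=H(\lfloor X/\Gamma^n\rfloor\mid\mathcal A)+n\log\Gamma-\sum_{j<n}d_j .
\]
The variable $\lfloor Y/\Gamma^n\rfloor$ takes at most $3(2W+1)/\Gamma^n$ values. By \eqref{contra} and \eqref{HV}, the deficits of the three pairs therefore add up to at most $3\eps_1J$ for large $N$. Call a level \emph{good} if its three deficits are at most $\sqrt{\eps_1}$. At most $3\sqrt{\eps_1}J$ levels are not good.

Fix a good level $j$, and put $r=\Gamma^j$ and $s=mr$. By Pinsker's inequality, resampling the $j$-th digit of $X$ uniformly changes the law of $(\mathcal A,\lfloor X/r\rfloor)$ by at most $\eps_1^{1/4}$ in total variation. The resampled law changes by at most $1/\Gamma$ under a unit shift of the second coordinate. Consequently, for $|i|\le\ell m$,
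\begin{equation}\label{tv}
(\mathcal A,\lfloor X/r\rfloor+i)\ \text{ and }\ (\mathcal A,\lfloor X/r\rfloor)\ \text{ have laws at distance at most }\ \vartheta:=2\eps_1^{1/4}+\ell m/\Gamma .
\end{equation}

\subsection{Step 2: consecutive increments of $\Lambda$ nearly agree}

Let $\rho=V-r\lfloor V/r\rfloor$, and put
\[
X_i=\Lambda_{is-\rho}-\Lambda_{(i-1)s-\rho},\qquad i\in\Z .
\]
We have $\Lambda_{is-\rho}=\log\sum_y\exp[h(y)+g^*(y+r(\lfloor V/r\rfloor+im))]$. By \eqref{tv}, the laws of $(X_i,X_{i+1})$ and $(X_0,X_1)$ are thus at distance at most $\vartheta$ for $|i|\le\ell$.

Let $\hat h(i)$ and $\hat g(i)$ be the maxima of $h$ and $g$ over the block $[ir,(i+1)r)$. Let $\iota=\lfloor Y/r\rfloor$, and put
\begin{align*}
\mathsf h_0&=\hat h(\iota-m)-\hat h(\iota), & \mathsf h_1&=\hat h(\iota)-\hat h(\iota+m),\\
\mathsf g_0&=\hat g(\iota)-\hat g(\iota-m), & \mathsf g_1&=\hat g(\iota+m)-\hat g(\iota).
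\end{align*}
By \eqref{tv}, the laws of $\mathsf h_0$ and $\mathsf h_1$ are at distance at most $\vartheta$, and so are those of $\mathsf g_0$ and $\mathsf g_1$.

Define the error term
\[
\cR=2\sum_{i=-1}^1\ \max_{|u|,|u'|\le r}|\Lambda_{is+u}-\Lambda_{is+u'}|-\log\nu_t(Y)+2\log\kappa .
\]
Since $Y$ takes at most $2W+1$ values on $\cG$, we have $E_\bQ[-\log\nu_t(Y)]\le C_\eta\log N$. As $r\ge N^{1/100}$, it follows that
\begin{equation}\label{err}
E_\bQ\cR\le C_\eta\sqrt r .
\end{equation}

For all $y,y'$ we have $h(y)+g(y')\le\Lambda_{y'-y}$. On the other hand, \eqref{nu} gives $h(Y)+g(Y)\ge\Lambda_0+\log\nu_t(Y)-2\log\kappa$. Hence, for $|l'-l|\le1$,
\begin{equation}\label{basic}
\hat h(\iota+lm)+\hat g(\iota+l'm)-h(Y)-g(Y)\le\Lambda_{(l'-l)s-\rho}-\Lambda_{-\rho}+\cR .
\end{equation}
This remains true when $h(Y)+g(Y)$ is replaced by the larger quantity $\hat h(\iota)+\hat g(\iota)$. The choices $(l,l')=(0,1),(-1,0),(0,-1),(1,0),(1,1)$ give, in this order,
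\begin{equation}\label{five}
\mathsf g_1\le X_1+\cR,\quad \mathsf h_0\le X_1+\cR,\quad X_0\le\mathsf g_0+\cR,\quad X_0\le\mathsf h_1+\cR,\quad \mathsf g_1\le\mathsf h_1+\cR .
\end{equation}

Let $\delta$ be as in Proposition~\ref{p:pers}. Let $\psi$ equal $0$ below $\delta\sqrt s/4$, equal $1$ above $\delta\sqrt s/2$, and be linear in between. Let $\vartheta'=4E_\bQ\cR/(\delta\sqrt s)$, which is at most $C_\eta m^{-1/2}$ by \eqref{err}. The first and the third inequality in \eqref{five} give
\begin{align*}
E_\bQ\big(\psi(X_1)-\psi(\mathsf g_1)\big)_+&\le E_\bQ\big[\psi(X_1)-\psi(\mathsf g_1)\big]+\vartheta'\\
&\le E_\bQ\big[\psi(X_0)-\psi(\mathsf g_0)\big]+2\vartheta+\vartheta'\ \le\ 2\vartheta+2\vartheta' .
\end{align*}
In the same way, the fourth and the second inequality give
\[
E_\bQ\big(\psi(\mathsf h_1)-\psi(X_0)\big)_+\le E_\bQ\big[\psi(\mathsf h_0)-\psi(X_1)\big]+2\vartheta+\vartheta'\ \le\ 2\vartheta+2\vartheta' .
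\]
The fifth gives $E_\bQ(\psi(\mathsf g_1)-\psi(\mathsf h_1))_+\le\vartheta'$. Adding the three bounds, we obtain $E_\bQ(\psi(X_1)-\psi(X_0))_+\le4\vartheta+5\vartheta'$. Therefore
\begin{equation}\label{linear}
E_\bQ\big(\psi(X_{i+1})-\psi(X_i)\big)_+\le5(\vartheta+\vartheta'),\qquad|i|\le\ell .
\end{equation}

\subsection{Step 3: the profile stays low}

Suppose that $X_1\ge\delta\sqrt s/2$. Then one of the following two cases occurs.
\begin{itemize}
\item We have $\psi(X_i)=0$ for some $-\ell<i\le0$. Then $\sum_{-\ell<i\le0}(\psi(X_{i+1})-\psi(X_i))_+\ge1$. By \eqref{linear}, this has probability at most $5\ell(\vartheta+\vartheta')$.
\item We have $X_i>\delta\sqrt s/4$ for all $-\ell<i\le0$. Then $\Lambda_{-\rho}-\Lambda_{-\ell s-\rho}\ge\ell\delta\sqrt s/4$. By Corollary~\ref{c:gauss}(iii), this has probability at most $C_\eta\ell^{-1/2}$.
\end{itemize}
By \eqref{basic} with $(l,l')=(0,1)$, we have $g(Y+s)-g(Y)\le X_1+\cR$. Using \eqref{err} once more, we conclude that at every good level $j$, with $s_j=m\Gamma^j$,
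\begin{equation}\label{low}
\bQ\big(g(Y+s_j)-g(Y)>\delta\sqrt{s_j}\big)\le C_\eta\Big(\ell^{-1/2}+\ell m^{-1/2}+\ell^2m/\Gamma+\ell\eps_1^{1/4}\Big).
\end{equation}

\subsection{Step 4: conclusion}

Let $c_*$ and $\Gamma_0$ be as in Proposition~\ref{p:pers}. Fix $\eps_2\in(0,\frac18)$ so small that a set of $J$ elements has at most $e^{c_*J/4}$ subsets of size at most $4\eps_2J$. Choose $\ell$, then $m$, then $\Gamma\ge\Gamma_0$, and finally $\eps_1$, such that the right-hand side of \eqref{low} is at most $\eps_2$ and
\[
3\sqrt{\eps_1}\le\eps_2,\qquad \eps_1\le c_*/16 .
\]

Let $\mathcal E$ be the event that $g(Y+s_j)-g(Y)\le\delta\sqrt{s_j}$ at all but at most $4\eps_2J$ levels. Under $\bQ$, the expected number of levels where this inequality fails is at most $2\eps_2J$. Hence $\bQ(\mathcal E)\ge\frac12$.

Let $\mathbf R$ be the law of $(g,Y)$ under which $g$ has its law under $\P$, and $Y$ is independent of $g$ and uniform on the given interval of $2W+1$ sites. Under $\mathbf R$, the function $g(Y+\cdot)-g(Y)$ has the law of $g(\cdot)-g(0)$. Apply Proposition~\ref{p:pers} to each set of at least $(1-4\eps_2)J$ levels. Since $N^{-1/200}\le e^{1-J}$ by \eqref{levels}, a union bound gives
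\[
\mathbf R(\mathcal E)\le e^{c_*J/4}\big(2e^{-c_*J/2}+Ce^{-J}\big)\le Ce^{-c_*J/4}.
\]
The relative entropy of the $\bQ$-law of $(g,Y)$ with respect to $\mathbf R$ is therefore at least
\[
\bQ(\mathcal E)\log\frac1{\mathbf R(\mathcal E)}-\log2\ \ge\ \frac{c_*J}8-C .
\]
By the chain rule and \eqref{contra}, the same relative entropy is at most
\[
\log(1/\eta)+\log(2W+1)-H(Y\mid g)\ \le\ \log(1/\eta)+\frac{c_*J}{16} .
\]
For large $N$ these two bounds are incompatible. Thus \eqref{contra} fails, and by \eqref{levels} the proposition holds with $\eps=\eps_1/(200\log\Gamma)$. \qed

\end{document}
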